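\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\mc}{\mathcal}
\newcommand{\val}{\mathrm{val}^*}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\e}{\mathbf e}

\begin{document}
\title{Parallel Repetition Fails for Four Entangled Players via Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\eta>0$ we show that there is a finite one-round 4-player game $\mc G$, with classical questions and answers, whose entangled value satisfies
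\[1-\eta\le \val(\mc G^{\otimes n})\le\val(\mc G)<1\qquad\text{for all } n.\]
So repetition need not drive the entangled value to zero at any rate. The same holds for a game with two provers and two rounds. For two provers this number of rounds is optimal, since one-round games obey an exponential bound.

The proof packs infinitely many large games into one finite game, in which the players choose the size. The main tool is a lifting theorem that recovers exact finite modules from approximate representations of elementary matrix groups. It rests on the work of Alekseev, Liu and Thom on commutants of groups with property (T).
\end{abstract}

\section{Introduction}

A $k$-player game consists of a distribution on $k$-tuples of questions and a predicate on questions and answers. Each player sees one question and must answer without communicating. In the repeated game $\mc G^{\otimes n}$ the players face $n$ independent instances at once and must win all of them. The basic problem is whether this makes a game that cannot be won perfectly almost impossible to win.

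For classical players the answer is now known. Verbitsky~\cite{Ver96} showed that the value always tends to zero, and Raz~\cite{Raz98} obtained exponential decay for two players. With more players, good rates were long confined to special question distributions, such as connected ones~\cite{DHVY17} and the GHZ support, for which Liu, Lovett and Mittal~\cite{LLM26} gave a stretched exponential bound. Exponential decay for every game was recently proved by Gemini~\cite{Gem26}; see Mittal's exposition~\cite{Mit26}.

Games such as GHZ owe much of their interest to players who share entanglement. Write $\val(\mc G)$ for the supremum of the winning probability over finite-dimensional entangled strategies. For two players, Yuen~\cite{Yue16} proved that $\val(\mc G)<1$ implies $\val(\mc G^{\otimes n})\to0$, and the decay is now known to be exponential~\cite{OAI26,Jai26}. Zhao, Wang and Huang~\cite{ZWH26} proved exponential decay of the entangled bias of 3-player XOR games. These results suggest a repetition theorem for all entangled multiplayer games. We show that even the analogue of Verbitsky's theorem is false.

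\begin{theorem}[Four players]\label{thm:four}
For every $\eta>0$ there is a one-round 4-player game $\mc G$, with finite question and answer sets, such that $\val(\mc G)<1$ and $\val(\mc G^{\otimes n})\ge1-\eta$ for all $n$.
\end{theorem}

Adding idle players gives the same statement for every $k\ge4$. Our second result shows that the two-player theorem does not survive one extra round, even when the verifier draws all its questions in advance.

\begin{theorem}[Two provers, two rounds]\label{thm:two}
For every $\eta>0$ there is a finite 2-prover 2-round game $\mc G$, with classical messages and non-adaptive questions, such that $\val(\mc G)<1$ and $\val(\mc G^{\otimes n})\ge1-\eta$ for all $n$.
\end{theorem}

Repetition was known to fail in other models: for non-signalling players~\cite{HY19}, for computationally sound protocols~\cite{BIN97}, and for protocols with quantum interaction~\cite{BMZ26}. The results closest to our construction are classical lower bounds, in which the number of repetitions needed grows with the size of the answer sets~\cite{FV02} or, for four players, the question sets~\cite{Gem26,Mit26}. There the game must grow with $n$. Here one game serves for all $n$.

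Three limitations should be stated. The games are obtained by compactness, and we do not estimate their size or the gap $1-\val(\mc G)$. The soundness proof uses finite dimension, and we make no claim about commuting-operator strategies. Finally, the case of three entangled players in one round remains open, even on the GHZ support.

\subsection{Organization}
Section~\ref{sec:overview} sketches the argument and Section~\ref{sec:prelim} collects background. Section~\ref{sec:large} constructs the large games. Section~\ref{sec:lift} proves the lifting theorem, and Section~\ref{sec:systems} uses it to certify computations. Theorems~\ref{thm:four} and~\ref{thm:two} are proved in Sections~\ref{sec:four} and~\ref{sec:two}.

\section{Overview}\label{sec:overview}

\subsection{Step 1: Games That Are Lost Together}
We first construct 2-player games $\mc H_N$ with $N$-bit questions $s,t$ and long answers $\sigma,\tau$. Their entangled values are bounded away from $1$, uniformly in $N$. Yet for every $n$ there are sizes $N_1,\dots,N_n$ for which the players can make all $n$ winning conditions coincide. The use of one sum shared by all copies comes from~\cite{BIN97}. To stop a single copy from imitating the others, we let one length increase with the index while another decreases, as in the non-malleable protocols of Pass and Rosen~\cite{PR05}.

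\subsection{Step 2: One Finite Game for All Sizes}
In the finite game the players choose $N$, and they obtain $s,t$ by measuring their own state. The verifier never sees $s,t,\sigma,\tau$. It only tests relations among operators. We show that any near-solution of these relations determines a measurement whose outcome is a tuple $(N,s,t,\sigma,\tau)$ accepted by $\mc H_N$.

The verifier must also check that $s$ is random and that $\tau$ does not depend on it, and likewise for $t$ and $\sigma$. These checks disturb $s$ or $t$. So each test carries two bits $(l,k)$, where $l=1$ promises that $s$ is left alone and $k=1$ promises the same for $t$. Alice and Bob always know both bits, Charlie always knows $l$, and Dave always knows $k$. In the repeated game, Charlie can therefore read $s$ in every coordinate with $l=1$, and Dave can read $t$ in every coordinate with $k=1$. This is all that the strategy of Step 1 needs.

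\paragraph{Why Property (T)?}
Reading $N$ bits requires words in the operators whose length grows with $N$, while the players' error does not shrink with $N$. Property (T) lets us correct each intermediate operator before the errors add up. A self-improvement argument of this kind, for permutations, appears in Kun and Thom~\cite{KT19}. Elementary matrix groups and commutants of Kazhdan groups have also been used to build nonlocal games in~\cite{LIN26,GYZ26}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Games}
An entangled strategy consists of a state on a tensor product of finite-dimensional spaces, one for each player, and a measurement for each question. We may take the state pure and the measurements projective (PVMs). An \emph{involution} is a self-adjoint unitary. In a non-adaptive 2-round game, the verifier samples the questions of both rounds at the start, and each prover answers the first before seeing the second. Its repetition runs the $n$ first rounds together and then the $n$ second rounds. In both models $\val(\mc G^{\otimes n})\le\val(\mc G)$, as one sees by fixing the questions in $n-1$ coordinates.

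\subsection{Ultraproducts}
Fix a nonprincipal ultrafilter on the indices $m\in\mathbb N$. Limits, $o(1)$ and ``most $m$'' refer to it, and we often omit $m$. Let $\mc A_m$ be finite-dimensional $C^*$-algebras with tracial states $\tr$, and put $\|a\|_2^2=\tr(a^*a)$. The \emph{ultraproduct} $M=\prod\mc A_m$ consists of the bounded sequences modulo those with $\|a_m\|_2\to0$. Unitaries of $M$ are represented by sequences of unitaries. For PVMs in $\mc A_m$ we write $\Pi\approx\Pi'$ if $\sum_c\|\Pi_c-\Pi'_c\|_2^2\to0$. This relation is preserved when outcomes are merged.

The following is a standard rounding argument; compare~\cite{Vid22}.

\begin{lemma}\label{lem:trace}
Let $\rho_m$ be density matrices, and let $b$ range over countably many sequences of involutions with $\|b\rho b-\rho\|_1\to0$. Then there are algebras $\mc A_m$ of matrices, with tracial states, and unitaries $u_b\in\mc A_m$ such that:
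\begin{enumerate}[nosep]
\item $\mathrm{Tr}(\rho a)=(1+o(1))\tr(a)$, uniformly over positive $a\in\mc A_m$;
\item $\|(W(u)-W(b))\sqrt\rho\|_{\HS}\to0$ for every fixed word $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Powers--St\o rmer inequality, $\|[b,\sqrt\rho]\|_\HS\to0$. Group the eigenvalues $\lambda_i$ of $\rho$ by cutting the $\log\lambda$ axis into intervals of length $\gamma\le1$ with a random offset. Zero forms its own group. Let $\mc A_m$ be the block-diagonal matrices, and give each block its weight under $\rho$. Item 1 holds if $\gamma\to0$.

If $b'$ is the block-diagonal part of $b$, then
\[\E\|(b-b')\sqrt\rho\|_\HS^2\le\frac{O(1)}\gamma\sum_{i,j}|b_{ij}|^2\sqrt{\lambda_j}\,\big|\sqrt{\lambda_i}-\sqrt{\lambda_j}\big|\le\frac{O(1)}\gamma\|[b,\sqrt\rho]\|_\HS .\]
Let $\gamma\to0$ slowly and fix offsets for which the left side tends to $0$ for every $b$. Then $b'\sqrt\rho$, $b\sqrt\rho$ and $\sqrt\rho\,b$ agree up to $o(1)$. Moving letters across $\sqrt\rho$ one at a time gives item 2 for the $b'$. In particular $\|b'^2-1\|_2\to0$, so we may take $u_b$ to be the sign of $b'$.
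\end{proof}

\subsection{Property (T)}
A group with a finite generating set $\Sigma$ has \emph{property (T) with constant $C\ge1$} if, in every unitary representation, each vector $v$ is within $C\max_{g\in\Sigma}\|gv-v\|$ of an invariant vector. Property (T) is closed under extensions.

For an $\F_2$-algebra $R$, the group $\EL_d(R)$ is generated by the involutions $x_{ij}(a)=I+aE_{ij}$, $i\ne j$. Its \emph{standard generators} are those in which $a$ is $1$ or a generator of $R$.

\begin{theorem}[{\cite[Theorem 1.1]{EJ10}}]\label{thm:EJ}
If $R$ is finitely generated and $d\ge3$, then $\EL_d(R)$ has property (T) with constant $O_R(\sqrt d)$ for its standard generators.
\end{theorem}

\begin{lemma}\label{lem:semi}
Let $K$ have property (T) with constant $C$. Suppose each element of $P$ is a product of at most $c$ conjugates under $K$ of elements of a finite set $\Sigma_0\subseteq P$. Then $P\rtimes K$, with $\Sigma_0$ added to the generators, has property (T) with constant $O(cC)$.
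\end{lemma}
\begin{proof}
If the generators move $v$ by at most $\delta$, then $v$ is within $C\delta$ of a $K$-invariant vector $v'$. Every group element moves $v'$ by at most $c(1+2C)\delta$. The point of least norm in the closed convex hull of the orbit of $v'$ is invariant.
\end{proof}

We apply this as follows. A vector in $R^d$ with an entry $1$ lies in the $\EL_d(R)$-orbit of the basis vector $\e_1$, and every vector is a sum of three such vectors.

\begin{theorem}[\cite{ALT26}]\label{thm:ALT}
Let $\pi$ be a homomorphism from a group with property (T) into the unitary group of an ultraproduct of full matrix algebras. Then the commutant of its image is \emph{internal}: it equals $\prod\mc B_m$ for some $*$-subalgebras $\mc B_m$.
\end{theorem}

We use only two consequences. The center of the commutant is the ultraproduct of the centers of the $\mc B_m$. Also, an ultraproduct of maximal abelian subalgebras of the $\mc B_m$ is maximal abelian in the commutant. Both follow by averaging over unitary groups.\footnote{For these consequences it does not matter whether ``internal'' allows the matrix sizes to change by a factor $1+o(1)$. A PVM can be carried across such a change by adding or discarding an $o(1)$ fraction of an eigenbasis.}

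\section{Games That Are Lost Together}\label{sec:large}

Fix $q=2^r\ge\max(2,1/\eta)$ and a small constant $\epsilon=\epsilon(q)>0$. Call $N$ \emph{admissible} if $N=2r\cdot2^a3^b$ with $a,b\ge1$.

\begin{definition}[The game $\mc H_N$]
The questions $s,t\in\{0,1\}^N$ are uniform and independent. A prefix of $s$ encodes a table $S\in(\F_q^2)^{2^a}$ and a pointer $j\in[2^b]$. A prefix of $t$ encodes a table $T\in(\F_q^2)^{2^b}$ and a pointer $i\in[2^a]$. Put $\Phi_N(s,t)=\langle S_i,T_j\rangle\in\F_q$.

The answers are $\sigma=(\alpha,f)$ and $\tau=(\beta,g)$, encoded in binary. Here $\alpha$ has $\lfloor\epsilon2^a\rfloor$ bits, $\beta$ has $\lfloor\epsilon2^b\rfloor$ bits, and $f,g$ are $\F_q$-valued functions of $\beta$ and of $\alpha$ respectively. The players win if
\[f(\beta)+g(\alpha)+\Phi_N(s,t)\ne1 .\]
\end{definition}

\begin{lemma}\label{lem:hard}
If $\epsilon$ is small enough, then $\val(\mc H_N)\le1-1/(2q^2)$ for all admissible $N$.
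\end{lemma}
\begin{proof}
Consider first entangled players who receive uniform $x,y\in\F_q^2$ and output $u,v\in\F_q$. For a nontrivial additive character $\chi$, the $q^2\times q^2$ matrix $\chi(\langle x,y\rangle)$ has norm $q$. Hence $|\E\chi(u+v+\langle x,y\rangle)|\le1/q$, and Fourier inversion gives $\Pr[u+v+\langle x,y\rangle=1]\ge1/q^2$.

We reduce to this game by Uhlmann's theorem, as in~\cite{JPY14}. Fix a strategy for $\mc H_N$ and the pointers $i,j$. Let each player prepare their table in superposition and measure coherently, and then give each a copy of the other's string $\alpha$ or $\beta$. Write $\psi_{xy}$ for the resulting pure state conditioned on $S_i=x$ and $T_j=y$. Write $\psi_{x\cdot}$ for the state conditioned on $S_i=x$ alone. In these states the first player can compute $f(\beta)$ and the second can compute $g(\alpha)$.

Let $B$ be the second player's register before he measures. It is independent of $S$, so for each $j$ we have $\sum_iI(S_i;\alpha B)\le I(S;\alpha B)\le\epsilon2^a$. His part of $\psi_{x\cdot}$ arises from $\alpha B$ by a channel that does not depend on $x$. Pinsker's inequality and Uhlmann's theorem give unitaries $U_x$ of the first player with $\|U_x\psi_{0\cdot}-\psi_{x\cdot}\|=O_q(\epsilon^{1/4})$, on average over $i,j$. Projecting onto $T_j=y$ gives the same bound for $\|U_x\psi_{0y}-\psi_{xy}\|$. By symmetry the second player has unitaries $V_y$ with $V_y\psi_{00}$ equally close to $\psi_{0y}$.

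So players who share $\psi_{00}$ can prepare $\psi_{xy}$ up to error $O_q(\epsilon^{1/4})$. Hence the strategy loses with probability at least $1/q^2-O_q(\epsilon^{1/4})$.
\end{proof}

\begin{lemma}\label{lem:together}
For every $n$ there are admissible $N_1,\dots,N_n$ and answers $\sigma^h(s^1,\dots,s^n)$, $\tau^h(t^1,\dots,t^n)$, $h\in[n]$, that win all the games $\mc H_{N_h}$ whenever $\sum_h\Phi_{N_h}(s^h,t^h)\ne1$.
\end{lemma}
\begin{proof}
Take $a_h=c(n+h)$ and $b_h=c(2n+1-h)$ for a large constant $c$. In game $h$, let $\alpha$ list the first player's tables and pointers from the games $h'<h$. This takes at most $4r2^{a_h-c}+2cn^2\le\epsilon2^{a_h}$ bits. Likewise let $\beta$ list the second player's tables and pointers from the games $h'>h$. The first player can then choose $f$ with $f(\beta)=\sum_{h'>h}\Phi_{N_{h'}}(s^{h'},t^{h'})$. The second can choose $g$ so that $g(\alpha)$ is the corresponding sum over $h'<h$.
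\end{proof}

\section{Lifting Approximate Representations}\label{sec:lift}

Let $R$ be a free associative $\F_2$-algebra on finitely many generators, let $d$ be large in terms of $R$, and put $G=\EL_d(R)$. Let $K$ be the group of block lower triangular $(d+3)\times(d+3)$ matrices over $R$ whose diagonal blocks lie in $G$ and $\EL_3(R)$. Define
\[\Gamma_d(R)=R^{d+3}\rtimes K,\qquad g^{-1}z(w)g=z(wg),\]
where $z(w)$ denotes the row vector $w$. Its standard generators are the $z(\e_i)$ and the standard elementary matrices in $K$. We regard $R^d$ as the first $d$ coordinates.

Let $H$ be generated by all $z(w)$ and by the matrices in $K$ whose first diagonal block is the identity. Theorem~\ref{thm:EJ} and two applications of Lemma~\ref{lem:semi} show that $H$ has property (T). Hence so does $\Gamma_d(R)=H\rtimes G$. The purpose of the three extra coordinates is that $z(w)$ is central in $H$ for $w\in R^d$.

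\begin{definition}[Lift]
Let $\pi:\Gamma_d(R)\to U(M)$ be a homomorphism, where $M=\prod\mc A_m$, and let the unitaries $u_g$ represent $\pi(g)$. A \emph{lift} is a sequence of homomorphisms $Z_m:R^d\to U(\mc A_m)$ with finite images such that $Z_m(\e_1)$ represents $\pi(z(\e_1))$ and
\[\sup_{w\in R^d}\|u_g^*Z_m(w)u_g-Z_m(wg)\|_2\to0\qquad\text{for each }g\in G .\]
\end{definition}

It suffices to check this on generators. It implies that $Z_m(w)$ represents $\pi(z(w))$ for each fixed $w$. The content of the definition is the uniformity in $w$.

\begin{theorem}[Lifting]\label{thm:lift}
If $d$ is large enough in terms of $R$, then every such $\pi$ has a lift.
\end{theorem}

\subsection{The Irreducible Case}
Assume here that the $\mc A_m$ are full matrix algebras and that only scalars commute with the image of $\pi$. Let $\mc Z$ be the center of the commutant of $\pi(H)$. By Theorem~\ref{thm:ALT}, $\mc Z=\prod\mc Z_m$ with $\mc Z_m$ abelian. It contains $\pi(z(w))$ for $w\in R^d$, and $G$ acts on it by $f^g=\pi(g)^*f\pi(g)$. A fixed element commutes with both $\pi(H)$ and $\pi(G)$, so it is a scalar. We may thus view $\mc Z$ as the bounded random variables of a probability space on which $G$ acts ergodically.

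Let $G_1=\langle x_{ij}(a):i\ne1\rangle\cong R^{d-1}\rtimes\EL_{d-1}(R)$. It has property (T) with constant $O(\sqrt d)$ by Lemma~\ref{lem:semi}. It also contains the stabilizer of $\e_1$ in $\GL_d(\F_2)$. So for a $G_1$-invariant $\pm1$-valued $f\in\mc Z$ and nonzero $v\in\F_2^d$, we can define $f_v=f^g$, where $g\in\GL_d(\F_2)$ is any matrix with $\e_1g=v$. Write $f_i=f_{\e_i}$.

For linearly independent $u,v$, let $D(u,v)$ be the event $f_uf_v\ne f_{u+v}$. Its probability $\delta(f)$ does not depend on $u,v$. Call $f$ a \emph{parity} if $\delta(f)=0$. The parities form a group, which contains $\pi(z(\e_1))$. In the next two lemmas, implied constants do not depend on $d$.

\begin{lemma}\label{lem:decor}
Let $A(u,v)$ be an event of probability $\theta$, defined by a fixed Boolean function of $f_u,f_v,f_{u+v}$. If $u,v,u',v'$ are linearly independent, then
$\Pr[A(u,v)\cap A(u',v')]\le\theta^2+O(\theta/d)$.
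In particular, distinct parities are at distance at least $1$ in $\|\cdot\|_2$.
\end{lemma}
\begin{proof}
Let $X$ be the average of the indicators of $A(\e_{2i-1},\e_{2i})$ over $i\le d/2$. A generator $x_{jl}(a)$ can change the $i$th indicator only if $j\in\{2i-1,2i\}$. So it moves $X$ by $O(\sqrt\theta/d)$. Theorem~\ref{thm:EJ} and ergodicity give $\mathrm{Var}(X)=O(\theta/d)$. All pairwise covariances are equal, and the bound follows.

If a parity equals $-1$ with probability $\theta>0$, then $\theta=\Pr[f_1\ne f_3]\ge2\theta-2\theta^2-O(\theta/d)$. Hence $\theta\ge1/4$. Apply this to the product of two distinct parities.
\end{proof}

The next lemma adapts the majority argument of~\cite{BLR93}.

\begin{lemma}\label{lem:correct}
If $f$ is $G_1$-invariant and $\delta=\delta(f)\le1/d$, then $f$ differs from some parity with probability at most $4\delta$.
\end{lemma}
\begin{proof}
For $3\le j\le d$ put $y_j=f_{\e_1+\e_j}f_j$, and let $y$ be their average. Let $h$ be the conditional expectation of $y$ onto the $G_1$-invariant functions, and let $f'$ be the sign of $h$. Each $y_j$ differs from $f$ with probability $\delta$. So $\E[1-fh]=2\delta$, and $\Pr[f\ne f']\le2\delta$.

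A generator $x_{il}(a)$ of $G_1$ fixes every $y_j$ with $j\ne i$, so it moves $y$ by $O(\sqrt\delta/d)$. Therefore $\|y-h\|_2^2=O(\delta/d)$.

For $j\neq l$ we have $y_j=y_l$ outside $D(\e_1+\e_j,\e_l)\cup D(\e_1+\e_l,\e_j)$. Let $X$ be the fraction of ordered pairs $j\ne l$ for which $D(\e_1+\e_j,\e_l)$ occurs. Then $1-y^2\le4X$. Two random pairs share an index with probability $O(1/d)$, and otherwise Lemma~\ref{lem:decor} applies. So $\E X^2=O(\delta/d)$.

By Markov's inequality, $|y|>3/4$ and $|y-h|<1/4$ outside an event $B$ of probability $O(\delta/d)$. Off $B$, we have $f'=y_j$ for more than $3/4$ of the $j$. Off three translates of $B$ under $\GL_d(\F_2)$, some $j$ therefore satisfies
\[f'_1=f_{\e_1+\e_j}f_j,\qquad f'_2=f_{\e_1+\e_2+\e_j}f_{\e_1+\e_j},\qquad f'_{\e_1+\e_2}=f_{\e_1+\e_2+\e_j}f_j .\]
These give $f'_1f'_2=f'_{\e_1+\e_2}$. Thus $\delta(f')=O(\delta/d)\le\delta/2$. Iterating $f\mapsto f'$ converges in $L^2$ to the required parity.
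\end{proof}

\begin{lemma}\label{lem:mult}
For each parity $f$ and each $a\in R$ there is a parity $f\cdot a$ such that $f_i^{x_{ij}(a)}=f_i\,(f\cdot a)_j$ for all $i\ne j$. The map $f\mapsto f\cdot a$ is a group homomorphism.
\end{lemma}
\begin{proof}
Put $u_{ij}=f_if_i^{x_{ij}(a)}$. For distinct $i,j,k$, apply both sides of $x_{ik}(1)x_{kj}(a)=x_{kj}(a)x_{ik}(1)x_{ij}(a)$ to $f_i$. This gives $u_{kj}=u_{ij}$; call this function $u_j$. Permutation matrices permute the $u_j$.

Given $x_{kl}(b)$ with $k\ne j$, choose $i\notin\{j,k,l\}$. Then $x_{kl}(b)$ fixes $f_i$ and commutes with $x_{ij}(a)$, so it fixes $u_j$. Hence $u_1$ is $G_1$-invariant. Finally, apply $x_{31}(a)x_{12}(1)=x_{12}(1)x_{31}(a)x_{32}(a)$ to $f_3$. This gives $u_1^{x_{12}(1)}=u_1u_2$. So $f\cdot a:=u_1$ is a parity, and it is clearly multiplicative in $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift} in the irreducible case]
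Define the \emph{defect} of an involution $f\in\mc Z$ as the largest of $\|f^g-f\|_2$, over the generators $g$ of $G_1$, and $\|f^{x_{12}(1)}-ff^{(12)}\|_2$. Here $(12)$ is a permutation matrix. Define the defect in $\mc Z_m$ in the same way, using the $u_g$. Parities are exactly the involutions of defect zero. By property (T) of $G_1$ and Lemma~\ref{lem:correct}, there is $\epsilon_0>0$ such that each involution in $\mc Z$ of defect at most $\epsilon_0$ is within $0.01$ of a parity.

It follows that, for most $m$, any two involutions in $\mc Z_m$ of defect at most $\epsilon_0$ are at distance less than $0.03$ or more than $0.9$. They thus fall into clusters. Let $W_m$ consist of one element of least defect from each cluster.

Every sequence $f_m\in W_m$ represents a parity. Indeed, it lies within $0.01$ of a parity, whose representatives belong to the same clusters and have defect $o(1)$; so the defect of $f_m$ is $o(1)$. Conversely, every parity is represented by such a sequence, and two sequences represent the same parity only if they agree for most $m$.

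Define products in $W_m$, and maps $f\mapsto f\cdot a$ for the generators $a$ of $R$, by evaluating the formulas above with the $u_g$ and rounding to the nearest point of $W_m$. Consider the finitely many identities saying that $W_m$ is an $\F_2$-vector space and that these maps are linear. They hold for parities. So they hold \emph{exactly} for most $m$, since counterexamples for most $m$ would give a counterexample among parities. As $R$ is free, $W_m$ is then a finite right $R$-module.

Let $\Theta_m(f^1,\dots,f^d)$, for $f^i\in W_m$, be an involution in $\mc Z_m$ nearest to $\prod_i(f^i)_i$. The map $\Theta_m$ is multiplicative up to a uniform error $o(1)$. Apply the linearity test of~\cite{BLR93} at each atom of $\mc Z_m$. This gives a homomorphism $\Theta'_m$ that is within $o(1)$ of $\Theta_m$ on average. It is then within $o(1)$ everywhere, since each point is a sum of two uniformly distributed points.

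Let $f_m\in W_m$ represent $\pi(z(\e_1))$, and put $Z_m(w)=\Theta'_m(f_m\cdot w_1,\dots,f_m\cdot w_d)$. By Lemma~\ref{lem:mult}, the covariance relation holds in $M$ for the standard generators of $G$, along every sequence $w_m$. This is the required uniformity.
\end{proof}

\subsection{The General Case}
\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $u$ be a tuple of unitaries indexed by the generators of $\Gamma=\Gamma_d(R)$. Let $C$ be a property (T) constant for $\Gamma$, and let $r_1,r_2,\dots$ list its relators. Define
\begin{align*}
\mathrm{def}(u)&=\textstyle\sum_i2^{-i}\|r_i(u)-1\|_2^2,\\
\mathrm{err}(u)&=\textstyle\inf_Z\Big(\|Z(\e_1)-u_{z(\e_1)}\|_2^2+\sum_g\sup_w\|u_g^*Z(w)u_g-Z(wg)\|_2^2\Big),\\
\mathrm{red}(u)&=\textstyle\sup_{\|x\|\le1}\Big(\|x-\tr x\|_2^2-C^2\sum_\gamma\|[x,u_\gamma]\|_2^2\Big)\ \ge0 .
\end{align*}
Here $Z$ ranges over homomorphisms with finite image, $g$ over the generators of $G$, and $\gamma$ over those of $\Gamma$. We must show that $\mathrm{def}\to0$ implies $\mathrm{err}\to0$. For matrix algebras with $\mathrm{red}\to0$, this is the irreducible case.

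For a direct sum, $\mathrm{def}$ is the weighted average over the summands. The bounded quantity $\mathrm{err}$ is at most the weighted average. So if $\mathrm{err}$ stays away from $0$, Markov's inequality yields summands that again form a counterexample. We may thus assume that the $\mc A_m$ are full matrix algebras.

By Theorem~\ref{thm:ALT}, some $\mc D=\prod\mc D_m$ is maximal abelian in the commutant of $\pi(\Gamma)$. After an $o(1)$ change, $u$ is block diagonal for the minimal projections of $\mc D_m$. Let $x\in M$ commute with $\mc D$. Its projection onto the commutant of $\pi(\Gamma)$ lies in the closed convex hull of its conjugates. So this projection commutes with $\mc D$, and hence lies in $\mc D$. Therefore $\mathrm{dist}(x,\mc D)^2\le C^2\sum_\gamma\|[x,\pi(\gamma)]\|_2^2$.

Applied to block-diagonal contractions, this says that the weighted average of $\mathrm{red}$ over the blocks tends to $0$. Markov's inequality now gives a counterexample with $\mathrm{red}\to0$, which is impossible.
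\end{proof}

\subsection{Rigidity}
Let $R^*=\mathrm{Hom}(R,\F_2)$, with the left action $(av)(r)=v(ra)$ and the functional $\varphi(v)=v(1)$. A character of $R^d$ is a column $\xi\in(R^*)^d$, with $\xi(w)=\varphi(w\xi)$. A homomorphism $Z$ with finite image corresponds to a finitely supported PVM, through $Z(w)=\sum_\xi(-1)^{\xi(w)}\Pi_\xi$.

The module $V(\xi)=\{w\xi:w\in R^d\}$ is constant on $G$-orbits. It is finite if the orbit is finite, since every $w$ is a sum of three translates of $\e_1$.

\begin{lemma}\label{lem:orbit}
Let $\xi$ be uniform in a finite orbit with module $V$. If $\beta$ is a nonzero bilinear map on $V\times V$, then $\Pr[\beta(\xi_1,\xi_2)\ne0]\ge1/144$. If $V'$ is a proper subspace of $V$, then $\Pr[\xi_1\notin V']\ge1/144$.
\end{lemma}
\begin{proof}
For $w,w'$ uniform modulo the annihilator of $V$, the pair $(w\xi,w'\xi)$ is uniform in $V^2$. So some fixed $w,w'$ have $\Pr[\beta(w\xi,w'\xi)\ne0]\ge1/4$.

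Split the coordinates into three parts of size at least two, and split $w,w'$ accordingly. A piece $u$ of $w$ and a piece $u'$ of $w'$ both vanish at two coordinates $i,j$. Write $u=(u+\e_i)+\e_i$ and $u'=(u'+\e_j)+\e_j$. This expands $\beta(w\xi,w'\xi)$ into $36$ terms of the form $\beta(\e_1g\xi,\e_2g\xi)$ with $g\in G$, and the first claim follows. For the second, take $\beta(v,v')=v\otimes v'$ in $(V/V')^{\otimes2}$.
\end{proof}

\begin{lemma}\label{lem:rigid}
For each $m$, let $\zeta$ be a unit vector in a Hilbert space, and let $Z$ be a representation of $R^d$ on it with finite image and PVM $\Pi$. Suppose that for each generator $g$ of $G$ there is a unitary $U_g$ with
\[\|U_g\zeta-\zeta\|\to0,\qquad\sup_w\|(U_g^*Z(w)U_g-Z(wg))\zeta\|\to0 .\]
Then $\nu(\xi)=\|\Pi_\xi\zeta\|^2$ is within $o(1)$ in $\ell_1$ of a mixture of uniform distributions on finite orbits. If moreover $\|Z(\e_1)\zeta-\zeta\|\to0$, then $\nu(0)\to1$, and so $\sup_w\|Z(w)\zeta-\zeta\|\to0$.
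\end{lemma}
\begin{proof}
Parseval's identity on a finite quotient of $R^d$ gives $\sum_\xi\|(U_g^*\Pi_{g\xi}U_g-\Pi_\xi)\zeta\|^2\to0$. So $\sqrt\nu$ is almost invariant in $\ell_2((R^*)^d)$. By property (T) it is close to an invariant unit vector, which proves the first claim. For the second, $\varphi$ is nonzero on every nonzero $V(\xi)$. Apply Lemma~\ref{lem:orbit} to its kernel.
\end{proof}

\begin{corollary}\label{cor:unique}
The PVMs of any two lifts of $\pi$ satisfy $\Pi\approx\Pi'$. A unitary of $M$ that commutes with the image of $\pi$ commutes with $Z(w)$ up to $o(1)$, uniformly in $w$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:rigid} to $\zeta=1\in L^2(\mc A_m)$, the representation $a\mapsto Z(w)aZ'(w)$, and conjugation by $u_g$. For the second claim, conjugating a lift by such a unitary gives another lift.
\end{proof}

\section{Certifying a Computation}\label{sec:systems}

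\subsection{Configurations}
A \emph{configuration} on a finite set $F$ of \emph{fields} assigns to each $Y\in F$ a doubly periodic function $c_Y:\Z^2\to\F_2$. Fix $d'$ large enough for Theorem~\ref{thm:lift} over $\F_2[\theta]$. Let $F_{00}$ consist of a marker field $\kappa$ and two rows of fields, $s=(s_1,\dots,s_{d'+3})$ and $t=(t_1,\dots,t_{d'+3})$. Put $F_{10}=F_{00}\cup\{\sigma\}$ and $F_{01}=F_{00}\cup\{\tau\}$.

Let $\mathsf M$ be the following Turing machine, which reads row $0$ of a configuration rightwards from the origin. It checks that $\kappa$ is $1$ at the origin and finds the next position $N$ at which $\kappa$ is $1$. It accepts if $N$ is admissible and $\mc H_N$ accepts the questions and answers given by prefixes of $s_1,t_1,\sigma,\tau$. By periodicity it always halts.

\begin{lemma}\label{lem:wang}
There are a finite set $F_{11}\supseteq F_{10}\cup F_{01}$, finitely many translation-invariant local rules, and a rule at the origin, with the following properties. Every configuration that obeys the rules is accepted by $\mathsf M$. Conversely, suppose the fields in $F_{10}\cup F_{01}$ are $L$-periodic and constant on columns, and $\mathsf M$ accepts within $L-4$ steps. Then they extend to an $L$-periodic configuration that obeys the rules.
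\end{lemma}
\begin{proof}
This is the usual simulation by tiles~\cite{Wan61}. A cell is blank, or it belongs to a horizontal segment with marked ends that encodes an instantaneous description of $\mathsf M$. The origin is a one-cell segment in the initial state. A segment that is not flagged as final forces its successor in the next row. The successor is one cell longer, and the new cell is copied from the input in row $0$, which is passed upwards by making the input fields constant on columns. The final flag is constant along a segment and is allowed only in the accepting state. The rejecting state is forbidden.
\end{proof}

Let $\theta$ act on fields by the unit horizontal shift. A copy $\Lambda_s$ of $\Gamma_{d'}(\F_2[\theta])$ then acts on configurations by $z(w):s\mapsto s+w\kappa$ and $g:s\mapsto sg^{-1}$. It fixes the other fields. A second copy $\Lambda_t$ acts on $t$ in the same way.

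\subsection{The Four Constraint Systems}
Let $R_0$ be the free $\F_2$-algebra on $U_i,\bar U_i,p_i$ for $i=1,2,3$. For $l,k\in\{0,1\}$, obtain $R_{lk}$ by adjoining free generators $p_0$, $\iota$ and the fields in $F_{lk}$. Fix $d$ large enough for all these algebras. Write $p=p_1p_2p_3$ and $e=p_0p$. For $j\in\Z^3\supseteq\Z^2$, write $U^j=U_1^{j_1}U_2^{j_2}U_3^{j_3}$, with $\bar U_i$ standing for the inverse, and $p^{(j)}=U^jpU^{-j}$.

Let $\mc R_{lk}\subset R_{lk}$ be a finite set whose vanishing expresses the following.
\begin{enumerate}[label=(R\arabic*),nosep]
\item $\bar U_i$ is inverse to $U_i$, and $p_0,\dots,p_3$ are idempotent. All these elements commute, except that $p_i$ need not commute with $U_i^{\pm1}$.
\item $\iota$ commutes with $R_0$, and $p_0\iota=\iota$.
\item Each field commutes with $p_0,\dots,p_3$ and with $U_1U_2U_3$.
\item If $l=k=1$, write each rule of Lemma~\ref{lem:wang} as the vanishing of a polynomial $P$ in the elements $U^{-j}YU^j$. Then $Pp_0=0$ for the local rules, and $Pe=0$ for the rule at the origin.
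\end{enumerate}

A standard generator $\lambda$ of $\Lambda_s$ or $\Lambda_t$ adds $\kappa$, another field $Y$, or its shift $U_1Y\bar U_1$ to one field. This substitution is an involutive automorphism $\alpha_\lambda$ of $R_{lk}$, and hence of $\Gamma_d(R_{lk})$. Let $\Delta_{lk}$ be the group generated by $\Gamma_d(R_{lk})$, by $\Lambda_s$ if $l=0$, and by $\Lambda_t$ if $k=0$, with the relations:
\begin{enumerate}[label=(G\arabic*),nosep]
\item $x_{12}(r)=1$ for $r\in\mc R_{lk}$, and $z((1+U_i)\e_1)=1$.
\item $\lambda\gamma\lambda=\alpha_\lambda(\gamma)$ for $\gamma\in\Gamma_d(R_{lk})$ and each standard generator $\lambda$ that is present. If $\Lambda_s$ and $\Lambda_t$ are both present, they commute.
\end{enumerate}
We require two more things of a representation.
\begin{enumerate}[label=(G\arabic*),nosep,start=3]
\item $x_{12}(e)$ is the identity on the $+1$ eigenspace of $z(e\,\e_2)$.
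\item $z(\iota p\,\e_1)$ anticommutes with some involution.
\end{enumerate}
The elementary matrices, the $z(w)$, and the standard generators of $\Lambda_s,\Lambda_t$ are called \emph{named} elements.

A \emph{constraint system} has countably many $\pm1$ variables and constraints. A constraint is a finite set of variables with a list of allowed assignments. A \emph{solution} assigns involutions to the variables, so that those in each constraint commute and have allowed joint eigenvalues. We now encode the conditions above in a constraint system, in the spirit of~\cite{Slo20}.

To force variables $a,b$ to anticommute, we put them at positions $(1,1)$ and $(2,2)$ of a magic square~\cite{Mer90} whose other entries are new variables. Conversely, anticommuting $a,b$ extend to a solution of the square. With the Pauli operators $X,Z$ of one extra qubit, its rows are $(a,X,aX)$, $(Z,b,bZ)$ and $(aZ,bX,abZX)$.

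\begin{definition}[The system $\mc S_{lk}$]
The variables are the named elements of $\Delta_{lk}$, two variables $z_1,z_2$, and variables $A^0_u,A^1_u,A_{u,u'},B^0_u,B^1_u,B_{u,u'}$ for $u,u'\in\Delta_{lk}$, together with those needed for anticommutation. The constraints are (G3), (G4), and the following.
\begin{enumerate}[nosep]
\item $z_1$ and $z_2$ commute. Each $A_{u,u'}$ anticommutes with $z_1$, and each $B_{u,u'}$ with $z_2$.
\item $A_{u,u'}$ equals $A^0_u$ if $z_2=1$ and $A^1_{u'}$ otherwise. The same holds for $B$, with $z_1$ in place of $z_2$.
\item $A_{u,u'}$ commutes with $B_{v,v'}$ whenever $v'u=u'v$.
\item $g=A_{g,g}A_{1,1}$ for each named $g$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:bcs}
In a solution of $\mc S_{lk}$ in $M$, the named variables extend to a homomorphism $\Delta_{lk}\to U(M)$ satisfying (G3) and (G4).
\end{lemma}
\begin{proof}
The pairs $(z_1,A_{1,1})$ and $(z_2,B_{1,1})$ generate two qubits, so $M=M_4(\mathbb C)\otimes M_0$. The operator $A_{u,u'}$ sends $|00\rangle$ to $|10\rangle$ with a unitary coefficient $a_0(u)\in M_0$, and $|01\rangle$ to $|11\rangle$ with coefficient $a_1(u')$. Define $b_0,b_1$ from $B$ in the same way. All four functions equal $1$ at the identity.

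Item 3 says that $b_1(v')a_0(u)=a_1(u')b_0(v)$ whenever $v'u=u'v$. Setting two of the arguments to $1$ shows that the four functions coincide. Setting only $v=1$ shows that they are multiplicative. Item 4 gives $g=1\otimes a_0(g)$.
\end{proof}

\subsection{Honest Solutions}\label{sec:honest}
Fix an admissible $N$ and answers $\sigma,\tau$ for $\mc H_N$. Let $L$ be large in terms of $N$. Fields are now functions on $\Z_L^2$. The marker $\kappa$ is the indicator of columns $0$ and $N$, and the fields $\sigma,\tau$ hold the answers, padded with zeros. The rows $s,t$ range over all fields that are constant on columns. For $\mc S_{11}$ we consider only accepted values of $(s,t)$, and fill in the other fields by Lemma~\ref{lem:wang}.

Let $V=V_1\oplus V_2$, where each summand is $\F_2^{\Z_L^3}$. On both summands, $U_i$ is the shift in direction $i$ and $p_i$ is the projection onto $\{j_i=0\}$. Let $p_0(v_1,v_2)=(v_1,0)$ and $\iota(v_1,v_2)=(v_2,0)$. A field $Y$ acts on $V_1$ as multiplication by $Y(j_1-j_3,j_2-j_3)$, and on $V_2$ as zero. Let $\varphi(v_1,v_2)$ be the sum of the entries of $v_1$. Then (R1)--(R4) hold.

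Take the Hilbert space whose basis is indexed by $(s,t)$, a column $\xi\in V^{d+3}$, two control bits, and one bit for the magic squares. Matrices act by $\xi\mapsto g\xi$, the element $z(w)$ multiplies by $(-1)^{\varphi(w\xi)}$, and $\Lambda_s,\Lambda_t$ permute the values of $(s,t)$. This satisfies (G1)--(G3). For (G4), flip the entry of $\xi_1$ at the origin of $V_2$.

The variables $z_1,z_2$ read the control bits. If the second control bit is $i$, then $A^i_u$ flips the first, applying $u$ on $0\to1$ and $u^{-1}$ on $1\to0$; otherwise it does nothing. Put $A_{u,u'}=A^0_uA^1_{u'}$, and define $B$ symmetrically. This solves $\mc S_{lk}$.

Call $(s,t)$, the $V_2$-part of $\xi$ and the control bits the \emph{public register}, and the rest \emph{private}. Note that $V_1$ is a submodule and that fields act as zero on $V/V_1$. This gives the following properties.
\begin{enumerate}[label=(H\arabic*),nosep]
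\item Every variable is a symmetric signed permutation matrix. It induces a permutation of the public register, its \emph{shadow}, which does not depend on $\sigma$, $\tau$ or the private register.
\item The variables of $\mc S_{lk}$ preserve $s$ if $l=1$, and they preserve $t$ if $k=1$.
\item If $Y$ is $1$ or a field, then $z(Y\iota\e_1)$ is diagonal and does not depend on the private register.
\end{enumerate}

\subsection{Reading a Configuration from a Solution}\label{sec:read}
Now take any solution of $\mc S_{lk}$ in an ultraproduct $M$. By Lemma~\ref{lem:bcs} and Theorem~\ref{thm:lift}, its restriction to $\Gamma_d(R_{lk})$ has a lift $Z$, with PVM $\Pi_\xi$. Draw $\xi$ with probability $\tr\Pi_\xi$. Call $\xi$ \emph{regular} if $V=V(\xi)$ is finite, $\mc R_{lk}$ annihilates $V$, $\varphi U_i=\varphi$ on $V$, and
\begin{equation}\label{eq:rankone}
\varphi(ev)\,ev'=\varphi(ev')\,ev\qquad\text{for all }v,v'\in V .
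\end{equation}

\begin{lemma}\label{lem:regular}
The outcome $\xi$ is regular with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:rigid} to $\zeta=1\in L^2(\mc A_m)$, with $Z$ acting by left multiplication and $U_g$ by conjugation. Up to $o(1)$, the law of $\xi$ is a mixture of uniform distributions on finite orbits.

For $r\in\mc R_{lk}$, covariance under $x_{12}(r)=1$ gives $\|Z(r'r\e_2)-1\|_2\to0$ uniformly in $r'$. Averaging over $r'$ in a suitable finite quotient shows that $r\xi_2=0$ with probability $1-o(1)$. Also $\varphi((1+U_i)\xi_1)=0$ with probability $1-o(1)$. By Lemma~\ref{lem:orbit}, these identities hold on all of $V$ with probability $1-o(1)$.

In the same way, (G3) shows that $Z(r'e\,\e_2)$ is uniformly close to $1$ on the $+1$ eigenspace of $Z(e\,\e_2)$. So with probability $1-o(1)$, the implication $\varphi(ev)=0\Rightarrow ev=0$ holds for $v=\xi_2$. By invariance it also holds for $\xi_1$ and $\xi_1+\xi_2$. These three implications give~\eqref{eq:rankone} at $(\xi_1,\xi_2)$. Since~\eqref{eq:rankone} is bilinear, Lemma~\ref{lem:orbit} finishes the proof.
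\end{proof}

Suppose $\xi$ is regular and $\xi(\iota pw)=1$ for some $w\in R_0^d$. Then $\varphi$ is nonzero on $eV$, so~\eqref{eq:rankone} gives $eV=\{0,v_0\}$ with $\varphi(v_0)=1$. Put $v_j=U^jv_0$; it spans the image of $p_0p^{(j)}$.

By (R1) and (R3), a field $Y$ commutes with $(U_1U_2U_3)^ap_i(U_1U_2U_3)^{-a}=U_i^ap_iU_i^{-a}$ for every $a\in\Z$. So it commutes with $p_0p^{(j)}$, and $Yv_j=c_Y(j)v_j$ for a bit $c_Y(j)$. The $U_i$ have finite order on $V$. Hence the bits with $j\in\Z^2$ form a configuration, which we call the \emph{label} of $\xi$. All other $\xi$ get the label $\bot$.

By (R2), the image of $\iota p^{(j)}$ lies in $\{0,v_j\}$. Therefore
\begin{equation}\label{eq:label}
\xi(Y\iota p^{(j)}w)=c_Y(j)\,\xi(\iota p^{(j)}w)\qquad(w\in R_0^d).
\end{equation}
For each $j$ some $w$ makes the last factor $1$, because $\varphi U^j=\varphi$. So for regular $\xi$, the values $\xi(\iota w)$ and $\xi(Y\iota w)$ with $w\in R_0^d$ determine whether the label is $\bot$, and if not they determine $c_Y$.

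\begin{proposition}\label{prop:label}
Let $\Pi_c$ be the PVM of the label.
\begin{enumerate}[nosep]
\item The label is $\bot$ with probability at most $1/2+o(1)$.
\item For $\mc S_{11}$, every label other than $\bot$ is accepted by $\mathsf M$.
\item If $l=0$ and $\hat s$ is a lift for $\Lambda_s$, then $\hat s(w)\Pi_c\hat s(w)\approx\Pi_{z(w)c}$ uniformly in $w$, where $z(w)\bot=\bot$. The same holds for a lift $\hat t$ for $\Lambda_t$ if $k=0$.
\item For $\mc S_{00}$, $\|[\hat s(w),\hat t(w')]\|_2\to0$ uniformly in $w,w'$.
\end{enumerate}
\end{proposition}
\begin{proof}
By (G4), $z(\iota p\e_1)$ has trace zero, which gives item 1. Item 2 follows by applying (R4) to the vectors $v_j$. Item 4 follows from two applications of Corollary~\ref{cor:unique}.

For item 3, let $\lambda$ be a standard generator of $\Lambda_s$. By (G2), both $u_\lambda Z(w)u_\lambda^*$ and $Z(\alpha_\lambda(w))$ are lifts of the representation composed with $\alpha_\lambda$. So $u_\lambda\Pi_\xi u_\lambda^*\approx\Pi_{\xi\circ\alpha_\lambda}$. In particular, $\xi$ and $\xi\circ\alpha_\lambda$ are both regular with probability $1-o(1)$. In that case their labels differ by $\lambda$, by~\eqref{eq:label}. Thus $u_\lambda\Pi_cu_\lambda^*\approx\Pi_{\lambda c}$.

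Now apply Lemma~\ref{lem:rigid}, over $\F_2[\theta]$, to $\zeta=\sum_c\Pi_c\otimes|c\rangle$ in $L^2(\mc A_m)\otimes\ell_2$. The operators $\hat s(w)$ and $u_\lambda$ act by conjugation on the first factor. The corresponding group elements permute the second factor, which involves only finitely many labels. The covariance hypothesis holds because $\sum_c\|a\Pi_c\|_2^2=\|a\|_2^2$. The conclusion is item 3.
\end{proof}

Both soundness proofs end with the following lemma. We write $u[\rho]=u\rho u^*$. For $w\in\F_2[\theta]$, adding $w$ to a pair $(\kappa,s_1)$ gives $(\kappa,s_1+w\kappa)$. The same applies to $(\kappa,t_1)$, and $\bot+w=\bot$.

\begin{lemma}\label{lem:end}
There is no sequence of bipartite states $\rho$, PVMs $P,Q$ on the two sides, and unitaries $X_w,Y_w$ ($w\in\F_2[\theta]$) on the two sides, with the following properties, uniformly in $w,w'$.
\begin{enumerate}[nosep]
\item $P$ outputs $\bot$ or fields $(\kappa,s_1,\sigma)$, and $Q$ outputs $\bot$ or $(\kappa,t_1,\tau)$. On $\rho$, with probability $1-o(1)$, either both output $\bot$, or they agree on $\kappa$ and $\mathsf M$ accepts. The second case has probability at least $1/2-o(1)$.
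\item The law of the outputs on $(X_w\otimes Y_{w'})[\rho]$ is within $o(1)$ of their law on $\rho$.
\item If $\bar P$ forgets $\sigma$, then $\sum_c\|(X_w\bar P_c-\bar P_{c+w}X_w)\sqrt\rho\|_\HS^2\to0$. The same holds for $Y_w$ and the PVM $\bar Q$ that forgets $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Measure $\bar P\otimes\bar Q$, obtaining $(c,c')$. Apply $X_w\otimes Y_{w'}$, where $w,w'$ are independent uniform polynomials of degree below a bound that exceeds every period occurring in $P,Q$. Then measure $P\otimes Q$.

By item 3, up to $o(1)$, the first measurement does not affect the law of the last, and the last outputs extend $c+w$ and $c'+w'$. By items 1 and 2, some pair $(c,c')$ other than $\bot$ has a common marker and leads to acceptance, with outputs extending $c+w$ and $c'+w'$, with conditional probability $1-o(1)$.

Fix this pair. Its marker determines an admissible $N$ and reads $1,0,\dots,0$ on $[0,N)$. So the map from the first $N$ coefficients of $w$ to the first $N$ bits of $s_1+w\kappa$ is unitriangular, and these bits are uniform. The same is true for $t_1+w'\kappa$.

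Now let two players share the state conditioned on $(c,c')$. Given a question of $\mc H_N$, each samples a polynomial conditioned on producing that question, applies the unitary, and measures. They win with probability $1-o(1)$, contradicting Lemma~\ref{lem:hard}.
\end{proof}

\section{Four Players}\label{sec:four}

\subsection{The Tests}
Each test has a \emph{type} $(l,k)\in\{0,1\}^2$. In type $(l,k)$, Charlie \emph{hosts} $\mc S_{l0}$ and Dave hosts $\mc S_{0k}$. In type $(1,1)$, Bob also hosts $\mc S_{11}$. Alice is never a host.

A \emph{host question} consists only of the name of the hosted system and one of its variables or constraints. The answer is a sign or an allowed assignment, respectively. A \emph{helper question} consists of the type, the hosts being tested, and a variable $b$. The answer is a sign.

\begin{description}
\item[Constraint test.] In type $(l,k)$, a host of $\mc S_{lk}$ receives either a variable $b$ or a constraint containing $b$. The other three players receive the helper question for $b$. The host's value for $b$ must equal the product of the other three answers.
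\item[Link test.] In type $(l,k)$, two hosts receive the same named variable $b$, and the other two players receive the helper question. The product of all four answers must be $1$. The variable is one of the following:
\begin{enumerate}[label=(\alph*),nosep]
\item a standard generator of $\EL_d(R_0)$;
\item a standard generator of $\Lambda_s$ if $l=0$, or of $\Lambda_t$ if $k=0$;
\item $z(Y\iota\e_1)$, where $Y$ is $1$ or a field of both systems. In this case the two hosts must also agree.
\end{enumerate}
\end{description}
There are countably many tests. Let $\mc G_m$ be the finite game that runs one of the first $m$ tests, chosen uniformly. Theorem~\ref{thm:four} follows from the next two propositions.

\subsection{The Repeated Game Is Easy}
\begin{proposition}\label{prop:easy}
For all $m$ and $n$, $\val(\mc G_m^{\otimes n})\ge1-1/q$.
\end{proposition}
\begin{proof}
In coordinate $h$, use the registers of Section~\ref{sec:honest} with the size $N_h$ from Lemma~\ref{lem:together}. Bob, Charlie and Dave each hold a public and a private register. Let $\mc K$ be spanned by the basis states on which their three public registers agree. Alice holds a copy of $\mc K$ that is maximally entangled with it.

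Let $(l_h,k_h)$ be the type in coordinate $h$. Every question of Alice or Bob determines the type. Every question of Charlie determines $l_h$, and every question of Dave determines $k_h$.

Alice, Bob and Charlie first measure $s$ in each coordinate with $l_h=1$, and let $s^h$ be the first $N_h$ bits of $s_1$. They put $s^h=0$ in the other coordinates, and compute all the answers $\sigma^h$ of Lemma~\ref{lem:together}. Alice, Bob and Dave do the same for $t$ and $\tau$. Given the $s^h$ and the pointers, the sum $\sum_h\Phi_{N_h}(s^h,t^h)$ is either zero or uniform. So it differs from $1$ with probability at least $1-1/q$. Assume that it does.

Every host now knows the fields that his honest solution requires, and Alice knows all of them. In each coordinate the state is maximally entangled on the subspace $\mc K'\subseteq\mc K$ given by the measured values. Each tested host measures his honest variable or constraint. Each of Bob, Charlie and Dave who is a helper measures the shadow of $b$.

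By (H1) and (H2), the product of their three observables for $b$ preserves $\mc K'$ and is real and symmetric there. Alice measures the same matrix on her copy, so the product of the four outcomes is $1$. Assignments to constraints are allowed, and (H3) gives the agreement required in (c). All $n$ coordinates are won.
\end{proof}

\subsection{The Single Game Is Hard}
\begin{proposition}\label{prop:sound}
For some $m$, $\val(\mc G_m)<1$.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of strategies that passes each fixed test with probability $1-o(1)$.

\emph{Solutions.} Consider a host's observable for $b$, asked alone or within a constraint. On the shared state it agrees, up to $o(1)$, with a product of observables of the other players. This product does not depend on the constraint. So these observables almost preserve his reduced state, and they agree with each other on it. Lemma~\ref{lem:trace} gives each of Bob, Charlie and Dave one ultraproduct, containing solutions of all the systems he hosts. Choose lifts and labels as in Section~\ref{sec:read}.

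\emph{Labels agree.} Take two hosts in the same type, with joint reduced state $\rho'$ and lifts $Z,Z'$. For each linked variable $b$, conjugation by $b\otimes b$ almost fixes $\rho'$, and hence $\zeta=\sqrt{\rho'}$. Let $Y$ be $1$ or a common field. Apply Lemma~\ref{lem:rigid} over $R_0$ to $\zeta$, with $w$ acting by left multiplication by $Z(Y\iota w)\otimes Z'(Y\iota w)$, and $U_g$ conjugation by $u_g\otimes u'_g$. The hypotheses follow from tests (a) and (c) and item 1 of Lemma~\ref{lem:trace}.

We conclude that, with probability $1-o(1)$, the two outcomes satisfy $\xi(Y\iota w)=\xi'(Y\iota w)$ for all $w\in R_0^d$. By~\eqref{eq:label}, the two labels are then both $\bot$ or agree on their common fields.

\emph{Translations cancel.} Let $\rho$ be the state of Charlie and Dave. Write $\hat s_C^{\,l},\hat t_C^{\,l}$ for Charlie's lifts in $\mc S_{l0}$, and $\hat s_D^{\,k},\hat t_D^{\,k}$ for Dave's lifts in $\mc S_{0k}$, where these exist. Evaluate each $\hat s$ at $w\e_1$ and each $\hat t$ at $w'\e_1$. Apply Lemma~\ref{lem:rigid} over $\F_2[\theta]$ to $\sqrt\rho$, with everything acting by conjugation. Tests (b) in types $(0,0)$, $(0,1)$ and $(1,0)$ give
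\[\hat s_C^{\,0}[\rho]\simeq\hat s_D^{\,0}[\rho],\qquad \hat s_C^{\,0}[\rho]\simeq\hat s_D^{\,1}[\rho],\qquad \hat t_C^{\,1}\hat t_D^{\,0}[\rho]\simeq\rho .\]
Here $\simeq$ means trace distance $o(1)$, uniformly in $w,w'$. With item 4 of Proposition~\ref{prop:label},
\[\hat t_C^{\,1}\hat t_D^{\,0}\hat s_C^{\,0}[\rho]\simeq\hat t_C^{\,1}\hat t_D^{\,0}\hat s_D^{\,0}[\rho]\simeq\hat s_D^{\,0}\hat t_C^{\,1}\hat t_D^{\,0}[\rho]\simeq\hat s_D^{\,0}[\rho]\simeq\hat s_D^{\,1}[\rho].\]
Therefore
\begin{equation}\label{eq:swap}
(\hat s_C^{\,0}\otimes\hat t_D^{\,0})[\rho]\simeq(\hat t_C^{\,1}\otimes\hat s_D^{\,1})[\rho].
\end{equation}

\emph{The contradiction.} Let $P$ output the fields $(\kappa,s_1,\sigma)$ of Charlie's label in $\mc S_{10}$. Let $Q$ output the fields $(\kappa,t_1,\tau)$ of Dave's label in $\mc S_{01}$. Put $X_w=\hat s_C^{\,0}$ and $Y_{w'}=\hat t_D^{\,0}$. We check the three items of Lemma~\ref{lem:end}.
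\begin{enumerate}[nosep]
\item Both labels agree with Bob's, to which items 1 and 2 of Proposition~\ref{prop:label} apply.
\item By item 3 of that proposition, conjugation by $\hat t_C^{\,1}$ almost fixes $P$, and conjugation by $\hat s_D^{\,1}$ almost fixes $Q$. Now use~\eqref{eq:swap}.
\item Charlie's labels in $\mc S_{10}$ and $\mc S_{00}$ both agree on $(\kappa,s_1)$ with Dave's label in $\mc S_{00}$. So $\bar P\approx\bar P'$, where $\bar P'$ reads $(\kappa,s_1)$ from Charlie's label in $\mc S_{00}$. Item 3 of the proposition gives the covariance of $\bar P'$ under $X_w$. The argument for $Q$ is symmetric.
\end{enumerate}
This contradicts Lemma~\ref{lem:end}.
\end{proof}

\section{Two Provers in Two Rounds}\label{sec:two}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Each test again has a type $(l,k)$. In the first round, prover 1 learns $l$ and prover 2 learns $k$. In the second round both learn $(l,k)$. Each prover is asked for an answer in only one of the two rounds. The tests are as follows.
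\begin{enumerate}[nosep]
\item In the second round, prover 2 receives a variable $b$ of $\mc S_{lk}$. Prover 1 receives $b$ or a constraint containing it.
\item Let $b$ be a named variable of both $\mc S_{l0}$ and $\mc S_{l1}$. Prover 1 receives it in the first round, and prover 2 in the second.
\item Let $b$ be a named variable of both $\mc S_{0k}$ and $\mc S_{1k}$. Prover 2 receives it in the first round, and prover 1 in the second.
\end{enumerate}
In each test the two values of $b$ must agree. Let $\mc G_m$ run one of the first $m$ tests.

\emph{The repeated game.} In each coordinate the provers share a maximally entangled state on the space of Section~\ref{sec:honest}. At the start, prover 1 measures $s$ wherever $l_h=1$ and computes the $\sigma^h$. Prover 2 measures $t$ wherever $k_h=1$ and computes the $\tau^h$. This lets each measure the honest operator for any first-round variable.

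By (H2), these operators preserve $s$ if $l_h=1$ and $t$ if $k_h=1$. So in the second round each prover can read from his own half the values that the other measured. Both then know all $\sigma^h$ and $\tau^h$, and they measure the same real symmetric operators. As in Proposition~\ref{prop:easy}, they win every coordinate with probability at least $1-1/q$.

\emph{The single game.} Suppose a sequence of strategies passes each test with probability $1-o(1)$. Each prover answers only once, so each sequence of questions up to that answer determines one measurement on his original space, which we may take projective. By test 1 and Lemma~\ref{lem:trace}, the second-round observables of prover 1 give solutions of all four systems in one ultraproduct $M$.

A first-round observable of prover 1 does not depend on $k$. So tests 1 and 2 force the solutions of $\mc S_{l0}$ and $\mc S_{l1}$ to agree on their common named variables. Test 3 does the same for $\mc S_{0k}$ and $\mc S_{1k}$.

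A lift restricts to a lift over a subalgebra with fewer generators. By Corollary~\ref{cor:unique} and~\eqref{eq:label}, the label PVMs of these pairs of systems therefore agree, in the sense of $\approx$, on their common fields. Let $P$ output $(\kappa,s_1,\sigma)$ from $\mc S_{10}$, and let $Q$ output $(\kappa,t_1,\tau)$ from $\mc S_{01}$. Let $X_w=\hat s(w\e_1)$ and $Y_w=\hat t(w\e_1)$.

Take for $\rho$ the mixture of maximally entangled states with $\mathrm{Tr}(\rho\,(a\otimes b^{\mathsf T}))=\tr(ab)$ for $a,b\in\mc A_m$. On its second side we use the transposes of $Q$ and $Y_w$. Items 1 and 3 of Lemma~\ref{lem:end} follow from Proposition~\ref{prop:label}, applied to $\mc S_{11}$ and $\mc S_{00}$ respectively. The same proposition shows that, up to $o(1)$, $X_w$ commutes with $Y_{w'}$ and with $Q$, and $Y_{w'}$ commutes with $P$. So the distribution $\tr(X_wP_cX_w\,Y_{w'}Q_{c'}Y_{w'})$ is within $o(1)$ of $\tr(P_cQ_{c'})$, which is item 2. This contradiction shows that $\val(\mc G_m)<1$ for some $m$.
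\end{proof}

\end{document}
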